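\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\def\cA{\mathcal A}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cP{\mathcal P}
\def\cQ{\mathcal Q}
\def\cS{\mathcal S}
\def\cU{\mathcal U}
\def\eps{\varepsilon}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}

\title{Korselt's criterion with arbitrary shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $a$ and $b$ be nonzero integers. We determine exactly when there
are infinitely many squarefree composite $n$ such that $p-a$ divides
$n-b$ for every prime $p\mid n$, answering a question of Alford,
Granville and Pomerance. Either an explicit divisibility obstruction
rules out all such $n$, or more than $x^{0.69}$ of them lie below $x$
for all large $x$.
\end{abstract}

\section{Introduction}

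We study the integers that satisfy Korselt's criterion when the two
shifts in it are allowed to be arbitrary. That is, for integers $a$
and $b$ we put
$$
\cK(a,b)=\{n\text{ squarefree and composite}~:~p-a\mid n-b
\text{ for all primes }p\mid n\},
$$
and we let $\cK(x;a,b)$ count the elements $n\le x$ of this set.

The set $\cK(1,1)$ consists of the Carmichael numbers. Alford,
Granville and Pomerance~\cite{AGP} proved that it is infinite, and in
the same paper they raised the corresponding problem for other pairs
$(a,b)$. Our purpose is to solve that problem.

If $a=0$, the condition says only that $n\mid b$. The case $b=0$ was
not part of the question and is of a different kind (see
Section~\ref{sec:remarks}). We therefore fix $a$ and $b$ with
$ab\ne0$.

Even so, $\cK(a,b)$ can be empty. An element $n$ of $\cK(-1,12)$ would
have an odd prime factor, which forces $2\mid n$. The condition at
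$p=2$ then gives $3\mid n$, and the condition at $p=3$ gives
$4\mid n$. To describe this obstruction in general we define a set
$\cS(a,b)$ of prime factors of~$b$. If $a$ is even or $b$ is odd, it
is empty. Otherwise it is the smallest set of primes which contains
$2$ and which, along with any $p$, contains the prime factors of
$\gcd(p-a,b)$. We call the pair $(a,b)$ \emph{admissible} if
$\gcd(p-a,b)$ is squarefree for every $p\in\cS(a,b)$. In particular,
$(a,b)$ is admissible if $a$ is even, if $b$ is odd, if $b$ is
squarefree, or if $a=b$.

\begin{theorem}\label{thm:main}
Let $a$ and $b$ be nonzero integers. If $(a,b)$ is not admissible,
then $\cK(a,b)$ is empty. If $(a,b)$ is admissible, then
$$
\cK(x;a,b)\ge x^{1-1/(2\sqrt e)-o(1)}\qquad(x\to\infty),
$$
where $1-1/(2\sqrt e)=0.6967\ldots$\,.
\end{theorem}

The exponent is that of a known result on shifted primes without
large prime factors, and our second theorem makes the dependence
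explicit. Given a positive integer $m$, we call a prime $p$
\emph{regular for $m$} if
$$
p\ne a\qquad\text{and}\qquad\gcd(p-a,m)=\gcd(p-a,b).
$$
A \emph{seed} is a squarefree $m\ge1$ all of whose prime factors are
regular for $m$. Writing $P^+(w)$ for the largest prime factor of $w$,
with $P^+(\pm1)=1$, we put
$$
\pi_m(y,\theta)=\big|\{p\le y~:~p\text{ is regular for }m,\
P^+(p-a)\le y^\theta\}\big|.
$$

\begin{theorem}\label{thm:transfer}
Let $a$ and $b$ be nonzero integers, let $m$ be a seed, and let
$0<\theta<1/2$. If $\pi_m(y,\theta)=y^{1-o(1)}$ as $y\to\infty$, then
$\cK(a,b)$ contains at least $x^{1-\theta-o(1)}$ multiples of $m$ up
to $x$, as $x\to\infty$.
\end{theorem}

Lemma~\ref{lem:smooth} verifies the hypothesis for every
$\theta>1/(2\sqrt e)$, subject to a parity condition on $m$. For many
pairs there is a seed for which all large primes are regular, and
stronger results from the literature can then be inserted as they
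stand.

\begin{cor}\label{cor:lichtman}
Suppose that every prime whose square divides $b$ also divides $a$, as
is the case if $b=a$ or if $b$ is squarefree. Then
$\cK(x;a,b)\ge x^{0.7156}$ for all large $x$.
\end{cor}

\begin{proof}
Let $m$ be the product of the primes that divide $b$ but not $a$. If
$p\nmid a$, then $p-a$ is coprime to $a$, so $p$ is regular for $m$.
In particular, $m$ is a seed. Lichtman~\cite[Theorem~1.1]{Li} has
shown that for $\theta>15/(32\sqrt e)=0.2843\ldots$ there are
$\gg y/(\log y)^{O(1)}$ primes $y<p\le2y$ with
$P^+(p-a)\le y^\theta$. Now apply Theorem~\ref{thm:transfer}.
\end{proof}

\begin{cor}\label{cor:one}
If $b$ is squarefree, of either sign, then $\cK(x;1,b)=x^{1-o(1)}$.
\end{cor}

\begin{proof}
Use the same seed together with~\cite[Theorem~1.2]{OA}, which gives,
for each fixed $0<\theta<1/4$, at least $y^{1-o(1)}$ primes
$2y<p\le5y$ with $P^+(p-1)\le y^\theta$.
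\end{proof}

The preprints \cite{Li} and \cite{OA} are used nowhere else in this
paper. A different choice of seed shows that each example generates
many more.

\begin{cor}\label{cor:multiples}
Every $m\in\cK(a,b)$ with $m\ne b$ divides at least $x^{0.6967}$
elements $n\le x$ of $\cK(a,b)$, once $x$ is large.
\end{cor}

\begin{proof}
For $p\mid m$ we have $p-a\mid m-b\ne0$, so $m$ is a seed. If $a$ is
odd, then any odd prime factor of $m$ shows that $m\equiv b\pmod2$.
Hence Lemma~\ref{lem:smooth} and Theorem~\ref{thm:transfer} apply.
\end{proof}

Few cases of Theorem~\ref{thm:main} seem to have been known. After
$\cK(1,1)$, the set $\cK(-1,-1)$ was shown to be infinite by
Wright~\cite{W2}, and $\cK(-1,1)$ by Zheng~\cite{Z}. The case in which
$a=1$ and $b>1$ is squarefree is elementary; see~\cite{HH}. It is
asserted in~\cite{AGP} that the method there extends to all pairs
$(a,1)$, but we know of no published proof. Larsen~\cite{La}, who
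found all the residue classes that contain infinitely many Carmichael
numbers, records the problem as open beyond $a,b\in\{\pm1\}$ and
suggests that his tools should reach $a=\pm1$ with $b$ odd. The
elements of $\cK(a,a)$ are studied in~\cite{BEP} under the name of
$a$-Korselt numbers. Wright~\cite{W1} proved that
$\cK(x;a,a)\gg x^{c/(\log\log\log x)^2}$ under the conjecture that
every reduced class modulo $r$ contains a prime $\ll r(\log r)^{O(1)}$;
see~\cite{W3} for further conditional work. We are not aware of an
earlier unconditional proof for any pair with $|a|\ge2$.

For the shifts $\pm1$ there has been much recent progress. The case
$b=1$ of Corollary~\ref{cor:one} is a conjecture of
Erd\H os~\cite{E}. It was proved by Kohlmeyer, Kruer, Howe and
Huffman~\cite{KKHH}, and a second proof is given in~\cite{Gr}. The
simultaneous conditions $p-1\mid n-1$ and $p+1\mid n+1$ are treated
in~\cite{Wil}. Both \cite{Gr} and \cite{Wil} adjoin auxiliary primes
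in order to correct a product of primes modulo a common modulus.

Our argument begins, as did that of Erd\H os, with many primes $p$ for
which the numbers $p-a$ have a small common multiple $W$. The
difficulty is that these primes might all lie in a subgroup of
$(\mathbb Z/W\mathbb Z)^*$ that misses the class we need. We do not
try to exclude this. Instead we take many products lying in a single
class modulo $W$, whichever class that may be, and correct all of them
with one very large prime $\ell$. This introduces the new modulus
$\ell-a$. Wright~\cite{W1} also appends a single prime, and he uses
his conjecture to keep the new part of the modulus very small. We let
it be large, and show that for most $\ell$ for which it has no small
prime factor, our products fill all of its reduced classes. The idea
of averaging over an auxiliary modulus to avoid biased characters
occurs, in another form, in~\cite{La}. Only classical information on
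the zeros of $L$-functions is required.

\medskip

The letters $p$, $q$ and $\ell$ always stand for primes, and $|\cA|$
is the size of a finite set $\cA$. We write $\varphi$, $\mu$ and
$\tau$ for the Euler, M\"obius and divisor functions, and a star on a
sum over characters restricts it to primitive ones. Constants implied
by $O$ and $\ll$, rates of decay in $o(1)$, and the meaning of
``large'' may depend on the fixed quantities $a$, $b$, $m$, $\theta$,
$\delta$ and $\eps$.

\section{Preliminary results}

\subsection{Algebraic results}

\begin{lemma}\label{lem:local}
If $\cK(a,b)$ is nonempty, then $(a,b)$ is admissible. If $(a,b)$ is
admissible, then there is a seed $m$ such that $m\equiv b\pmod2$ in
case $a$ is odd.
\end{lemma}

\begin{proof}
If $a$ is even or $b$ is odd, then the pair is admissible and $m=1$
will do. Suppose that $a$ is odd and $b$ is even, and write
$\cS=\cS(a,b)$.

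Let $n\in\cK(a,b)$. Since $n$ has an odd prime factor, $n-b$ is even,
and so $2\mid n$. For each $p\mid n$ the number $\gcd(p-a,b)$ divides
both $n-b$ and $b$. Hence it divides $n$, and in particular it is
squarefree. It follows that every prime in $\cS$ divides $n$, and then
that $(a,b)$ is admissible.

Conversely, let $(a,b)$ be admissible and let $m$ be the product of
the primes in $\cS$. This is an even squarefree divisor of $b$. We
have $a\notin\cS$, because $2\ne a$ and because, if $a$ is prime, it
divides $p-a$ only for $p=a$. For $p\in\cS$ the number $\gcd(p-a,b)$
is squarefree and has its prime factors in $\cS$, so it divides~$m$.
As $m\mid b$, it equals $\gcd(p-a,m)$. Thus $m$ is a seed.
\end{proof}

The next lemma will provide the residue class of the large prime
$\ell$.

\begin{lemma}\label{lem:class}
Let $m$, $h$ and $W$ be positive integers with $\gcd(m,W)=\gcd(b,W)$
and $\gcd(h,W)=1$. Then there is an integer $c$ coprime to $W$ such
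that
$$
mhc\equiv b\pmod W,
$$
and such that $q^{e+1}\nmid c-a$ whenever $q^e\,\|\,W$ with $e\ge1$.
\end{lemma}

\begin{proof}
By the Chinese Remainder Theorem it is enough to find $c$ modulo each
$q^{e+1}$. If $q^e\mid m$, then $q^e\mid b$, and we put $c_0=1$.
Otherwise $m$ and $b$ are exactly divisible by the same power $q^v$,
and we choose $c_0$ with $(m/q^v)hc_0\equiv b/q^v\pmod{q^e}$. In
either case both $c=c_0$ and $c=c_0+q^e$ are prime to $q$ and satisfy
$mhc\equiv b\pmod{q^e}$. At most one of them is congruent to $a$
modulo $q^{e+1}$.
\end{proof}

\subsection{Analytic results}

We begin with a theorem of Bombieri, Friedlander and
Iwaniec~\cite{BFI2,BFI3}, in the form recorded in~\cite[(3.1)]{FI}.

\begin{lemma}\label{lem:BFI}
For fixed $a\ne0$ and $A\ge0$, and for $y\ge3$, we have
$$
\sum_{\substack{r\le\sqrt y(\log y)^A\\ \gcd(r,a)=1}}
\Big|\pi(y;r,a)-\frac{\pi(y)}{\varphi(r)}\Big|
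\ll_{a,A} y\Big(\frac{\log\log y}{\log y}\Big)^2.
$$
\end{lemma}

Apart from the regularity condition, the following lemma is due to
Friedlander~\cite{Fr}, who built on work of Balog~\cite{Ba}. We go
through their argument in order to insert that condition.

\begin{lemma}\label{lem:smooth}
Let $m$ be a positive integer, with $m\equiv b\pmod2$ in case $a$ is
odd. Then $\pi_m(y,\theta)=y^{1-o(1)}$ for every fixed $\theta$ with
$1/(2\sqrt e)<\theta<1/2$.
\end{lemma}

\begin{proof}
Put $B=2|ab|m$, and let $d=2$ if $a$ is odd and $d=1$ if $a$ is even.
If $p-a=dw$ with $\gcd(w,B)=1$, then
$$
\gcd(p-a,m)=\gcd(d,m)=\gcd(d,b)=\gcd(p-a,b),
$$
so $p$ is regular for $m$.

For $u$ coprime to $B$, let $N(u)$ be the number of primes
$y/2<p\le y$ such that $p-a=duv$ for some $v$ coprime to $B$. For
large $y$, these $p-a$ are automatically coprime to $a$. So, if $R$ is
the product of the primes dividing $B$ but not $a$, then
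$$
N(u)=\sum_{e\mid R}\mu(e)\big(\pi(y;deu,a)-\pi(y/2;deu,a)\big).
$$
Here $\gcd(deu,a)=1$ and $\varphi(deu)=\varphi(de)\varphi(u)$. Put
$\Pi=\pi(y)-\pi(y/2)$. For every fixed $C$, Lemma~\ref{lem:BFI} gives
\begin{equation}\label{eq:Nu}
\sum_{\substack{u\le C\sqrt y\\ \gcd(u,B)=1}}
\Big|N(u)-\frac{\kappa\,\Pi}{\varphi(u)}\Big|=o(\Pi),
\end{equation}
where
$$
\kappa=\sum_{e\mid R}\frac{\mu(e)}{\varphi(de)}
=\frac1d\prod_{\substack{q\mid R\\q>2}}\Big(1-\frac1{q-1}\Big)>0.
$$

For fixed $L\ge2$ let $\cU_L$ be the set of integers coprime to $B$ in
$(\sqrt y/L,L\sqrt y\,]$, and let $\cU_L^*$ consist of those with a
prime factor exceeding $y^\theta$. We use the classical estimate
$$
\sum_{\substack{u\le T\\ \gcd(u,B)=1}}\frac1{\varphi(u)}
=\gamma_1\log T+\gamma_2+o(1)\qquad(T\to\infty),
$$
in which $\gamma_1>0$ and $\gamma_2$ depend only on $B$. It gives
\begin{equation}\label{eq:all}
\sum_{u\in\cU_L}\frac1{\varphi(u)}=2\gamma_1\log L+o(1).
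\end{equation}
Since $\varphi(qw)\ge(q-1)\varphi(w)$, we also have
$$
\sum_{u\in\cU_L^*}\frac1{\varphi(u)}\le
\sum_{y^\theta<q\le L\sqrt y}\frac1{q-1}
\sum_{\substack{\sqrt y/(Lq)<w\le L\sqrt y/q\\ \gcd(w,B)=1}}
\frac1{\varphi(w)}.
$$
The inner sum is always $O_L(1)$, and it is $2\gamma_1\log L+o(1)$
uniformly for $q\le\sqrt y/\log y$. The reciprocals of the remaining
$q$ add up to $o(1)$. By Mertens' theorem it follows that
\begin{equation}\label{eq:nonsmooth}
\sum_{u\in\cU_L^*}\frac1{\varphi(u)}\le2\gamma_1\rho\log L+o(1),
\qquad\text{where}\quad\rho=\log\frac1{2\theta}<\frac12.
\end{equation}

Now consider the triples $(p,u,v)$ with $y/2<p\le y$, $p-a=duv$,
$u\in\cU_L$ and $\gcd(v,B)=1$. For large $y$ each of them has
$v\in\cU_{5L}$. The number of triples with $P^+(uv)\le y^\theta$ is
therefore at least
$$
\sum_{u\in\cU_L}N(u)-\sum_{u\in\cU_L^*}N(u)-\sum_{v\in\cU_{5L}^*}N(v),
$$
and by \eqref{eq:Nu}, \eqref{eq:all} and \eqref{eq:nonsmooth} this is
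at least
$$
2\gamma_1\kappa\big((1-2\rho)\log L-\rho\log5+o(1)\big)\Pi.
$$
If $L$ is fixed large enough, this is $\gg y/\log y$. Each $p$ belongs
to at most $\tau(p-a)=y^{o(1)}$ triples, and the lemma follows.
\end{proof}

To find the prime $\ell$ we must sieve in a progression whose modulus
is too large for the Siegel--Walfisz theorem. We use Gallagher's prime
number theorem~\cite{Ga}, as formulated
in~\cite[Lemmas~4.1 and~4.3]{MV}.

\begin{lemma}\label{lem:gallagher}
There are absolute constants $C_1,C_2,C_3>0$ with the following
properties. Let $Z$ be large and
$\exp(\sqrt{\log Z})\le Q\le Z^{C_2}$. There is at most one primitive
character $\widetilde\chi$ of conductor $\widetilde r\le Q$ whose
$L$-function has a real zero $\beta\ge1-C_1/\log Q$. If this
exceptional character exists, then it is quadratic, $\beta$ is unique,
and $1-\beta\gg\widetilde r^{\,-1/2}(\log\widetilde r)^{-2}$. Moreover,
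$$
\sum_{f\le Q}\ \sideset{}{^*}\sum_{\chi\bmod f}
\Big|\sum_{Z/2<\ell\le Z}\chi(\ell)\log\ell-M(\chi)\Big|
\ll\eta\,Z\exp\Big(-C_3\frac{\log Z}{\log Q}\Big).
$$
Here $M(\chi)=\sum_{Z/2<n\le Z}1$ if $f=1$,
$M(\widetilde\chi)=-\sum_{Z/2<n\le Z}n^{\beta-1}$, and $M(\chi)=0$
otherwise. The factor $\eta$ is $(1-\beta)\log Q$ if $\widetilde\chi$
exists and $1$ if it does not.
\end{lemma}

We also need a special case of the fundamental lemma of the sieve; see
\cite[Fundamental Lemma~6.3]{IK}.

\begin{lemma}\label{lem:sieve}
There is an absolute constant $s\ge1$ with the following property. Let
$z\ge2$, let $\cQ$ be a set of odd primes not exceeding $z$, and let
$(w_n)$ be a finite sequence of nonnegative weights. For some $X>0$,
and for the squarefree $e$ composed of primes from $\cQ$, write
$\sum_{e\mid n}w_n=X/\varphi(e)+r_e$. Then the total weight of the
$n$ that have no prime factor in $\cQ$ is at least
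$$
\frac X2\prod_{q\in\cQ}\Big(1-\frac1{q-1}\Big)-\sum_{e\le z^s}|r_e|.
$$
\end{lemma}

For the rest of this section $\delta\in(0,1/2)$ is fixed, $H$ is large
in terms of $a$ and $\delta$ alone, and
\begin{equation}\label{eq:Z}
Z=H^{(\log\log H)^2}.
\end{equation}

\begin{lemma}\label{lem:rough}
Let $V\le H$ be a positive integer such that $aV$ is even, and let
$\gcd(c,V)=1$. Then there is a number $z\ge H^{1/\delta}$ for which at
least $Zz^{-\delta}$ primes $\ell\in(Z/2,Z]$ have the following two
properties: $\ell\equiv c\pmod V$, and every prime factor of $\ell-a$
either divides $V$ or exceeds $z$.
\end{lemma}

\begin{proof}
With $s$ as in Lemma~\ref{lem:sieve}, put
$$
z_1=H^{2/\delta},\qquad Q_1=Hz_1^s,\qquad z_2=Q_1^{4/\delta},\qquad
Q=Q_1^2z_2^s.
$$
These are fixed powers of $H$. Hence Lemma~\ref{lem:gallagher} applies
to $Q$ and $Z$, and the quantity $E=\exp(-C_3\log Z/\log Q)$ is
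$O((\log H)^{-3})$. We distinguish two cases.

If there is no exceptional character with $\widetilde r\le Q_1$, we put
$$
z=z_1,\qquad V'=V,\qquad c'=c,\qquad Y=\sum_{Z/2<n\le Z}1.
$$

If there is one, we put $z=z_2$ and
$V'=\lcm(V,\widetilde r)\le Q_1^2$. We then choose $c'\equiv c\pmod V$
coprime to $V'$ in such a way that $c'\not\equiv a\pmod q$ for each
prime $q$ that divides $V'$ but not $V$. This is possible because such
a $q$ is odd or divides $a$. In this case we put
$$
Y=\sum_{Z/2<n\le Z}\big(1-\widetilde\chi(c')n^{\beta-1}\big).
$$
Each term is at least $1-Q^{\beta-1}\gg\eta$, and $\eta\gg1/Q_1$.

In both cases $Y\gg\eta Z$. Let $e\le z^s$ be coprime to $aV'$. Then
$V'e\le Q<Z/2$. In the first case no character modulo $V'e$ is induced
by an exceptional one, since $V'e\le Q_1$. In the second case
$\widetilde r\mid V'$. Thus orthogonality of characters and
Lemma~\ref{lem:gallagher} give, in both cases,
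$$
\sum_{\substack{Z/2<\ell\le Z\\ \ell\equiv c'\ (\mathrm{mod}\ V')\\
e\mid\ell-a}}\log\ell
=\frac{Y+O(\eta ZE)}{\varphi(V'e)}
=\frac{X}{\varphi(e)}\big(1+O(E)\big),
\qquad X=\frac{Y}{\varphi(V')}.
$$
We apply Lemma~\ref{lem:sieve} to the numbers $\ell-a$, weighted by
$\log\ell$, taking for $\cQ$ the primes $q\le z$ with $q\nmid aV'$.
These primes are odd. The weight that remains is at least
$$
\frac X2\prod_{2<q\le z}\Big(1-\frac1{q-1}\Big)-O(XE\log z)
\gg\frac X{\log z}.
$$
So the number of surviving primes $\ell$ is $\gg Y/(V'(\log Z)^2)$.
For large $H$, this number exceeds $ZH^{-2}$ in the first case and
$ZQ_1^{-4}$ in the second. Each of these bounds equals $Zz^{-\delta}$.

Finally, let $\ell$ survive and let $q\le z$ divide $\ell-a$. Then
$q\nmid a$, as $\ell>|a|$ is prime. Hence $q\mid V'$, and the choice
of $c'$ forces $q\mid V$.
\end{proof}

\subsection{Products in residue classes}

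We come to the main lemma. It assumes nothing about the distribution
of the sets $\cA_j$ in residue classes. Their size is enough to show
that the characters which are biased on them have a sparse set of
conductors, and $\ell-a$ can be made to avoid these.

\begin{lemma}\label{lem:products}
Let $V$ and $c$ be as in Lemma~\ref{lem:rough}, and let
$J\ge5(\log\log H)^2$. Let $\cA_1,\ldots,\cA_J$ be sets of positive
integers not exceeding $H$, with $|\cA_j|\ge H^{1/2+\delta}$, such
that integers from different sets are coprime. Then there is a prime
$\ell\equiv c\pmod V$ in $(Z/2,Z]$ such that the largest divisor $k$
of $\ell-a$ coprime to $V$ has the following properties:
\begin{itemize}
\item[$(i)$] every prime factor of $k$ exceeds $H$;
\item[$(ii)$] every reduced class modulo $k$ contains at least
$|\cA_1|\cdots|\cA_J|/(2k)$ integers $h_1\cdots h_J$ with
$h_j\in\cA_j$.
\end{itemize}
\end{lemma}

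\begin{proof}
Let $z$ and the set $\cL$ of primes be given by Lemma~\ref{lem:rough},
so that $|\cL|\ge Zz^{-\delta}$. For $\ell\in\cL$ let $k_\ell$ be the
largest divisor of $\ell-a$ coprime to $V$. All its prime factors
exceed $z>H$, so $(i)$ holds for every $\ell\in\cL$.

For a Dirichlet character $\chi$ put
$$
\alpha_j(\chi)=\frac1{|\cA_j|}\Big|\sum_{h\in\cA_j}\chi(h)\Big|\le1,
$$
and define
$$
G(f)=\sideset{}{^*}\sum_{\chi\bmod f}\ \prod_{j=1}^J\alpha_j(\chi),
\qquad\Delta(\ell)=\sum_{\substack{f\mid k_\ell\\f>1}}G(f).
$$
The elements of the $\cA_j$ are coprime to $k_\ell$, so on them a
character modulo $k_\ell$ agrees with the primitive character that
induces it. Also, the coprimality hypothesis implies that a product of
elements taken from distinct specified sets $\cA_j$ determines its
factors. The number of products $h_1\cdots h_J$ in a reduced class $u$
modulo $k_\ell$ is therefore
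$$
\frac1{\varphi(k_\ell)}\sum_{\chi\bmod k_\ell}\overline\chi(u)
\prod_{j=1}^J\sum_{h\in\cA_j}\chi(h)
\ge\frac{|\cA_1|\cdots|\cA_J|}{\varphi(k_\ell)}\big(1-\Delta(\ell)\big).
$$
It remains to find $\ell\in\cL$ with $\Delta(\ell)\le1/2$.

We use the large sieve inequality~\cite[Theorem~7.13]{IK}
$$
\sum_{f\le D}\ \sideset{}{^*}\sum_{\chi\bmod f}
\Big|\sum_{n\le T}\lambda_n\chi(n)\Big|^2
\le(D^2+T)\sum_{n\le T}|\lambda_n|^2.
$$
Let $z\le F\le2Z$, and let $i$ be the least integer with
$H^i\ge4F^2$. By~\eqref{eq:Z} we have $i\le2(\log\log H)^2+2$, so
$2i\le J$. Given a set $I$ of $i$ indices, take for $\lambda_n$ the
indicator function of the products $\prod_{j\in I}h_j$. These are
distinct and at most $H^i$, whence
$$
\sum_{f\le2F}\ \sideset{}{^*}\sum_{\chi\bmod f}\
\prod_{j\in I}\alpha_j(\chi)^2
\le\frac{4F^2+H^i}{\prod_{j\in I}|\cA_j|}\le2H^{i(1/2-\delta)}.
$$
We apply this to two disjoint sets $I$ and use the Cauchy--Schwarz
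inequality, bounding the other $J-2i$ factors $\alpha_j(\chi)$ by $1$.
Since $H^i<4F^2H$ and $H\le F^\delta$, we obtain
\begin{equation}\label{eq:G}
\sum_{f\le2F}G(f)\le2(4F^2H)^{1/2-\delta}
\le4H^{1/2}F^{1-2\delta}\le4F^{1-3\delta/2}.
\end{equation}

For $\ell\in\cL$ we have $0<\ell-a\le2Z$. Thus a divisor $f>1$ of
$k_\ell$ lies in $(z,2Z]$, and a given $f$ divides $k_\ell$ for at
most $2Z/f$ primes $\ell\in\cL$. Using~\eqref{eq:G} with
$F=z,2z,4z,\ldots$, we find that
$$
\sum_{\ell\in\cL}\Delta(\ell)\le2Z\sum_{z<f\le2Z}\frac{G(f)}f
\ll Zz^{-3\delta/2}\le|\cL|\,z^{-\delta/2}\le|\cL|\,H^{-1/2}.
$$
As $H$ is large, some $\ell\in\cL$ has $\Delta(\ell)\le1/2$.
\end{proof}

\section{Proofs of the theorems}

\subsection{Proof of Theorem~\ref{thm:main}}

We deduce this from Theorem~\ref{thm:transfer}, which is proved
independently below. If $(a,b)$ is not admissible, then $\cK(a,b)$ is
empty by Lemma~\ref{lem:local}. If it is admissible, the same lemma
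provides a seed $m$ to which Lemma~\ref{lem:smooth} applies.
Theorem~\ref{thm:transfer} then gives
$\cK(x;a,b)\ge x^{1-\theta-o(1)}$ for every fixed $\theta$ with
$1/(2\sqrt e)<\theta<1/2$, and this is the stated bound.

\subsection{Proof of Theorem~\ref{thm:transfer}}

Fix $\eps$ with $0<\eps<1/2-\theta$, and put
$\delta=1/2-\theta-\eps$. For large $x$ define $y$, $t$ and $H$ by
$$
y^\theta(\log y)^4=\log x,\qquad t=\lceil y^\theta\rceil,\qquad H=y^t.
$$
Let $Z$ be given by~\eqref{eq:Z}, and let $J$ be the largest integer
with $mH^JZ\le x$. Since $\log x/\log H\sim(\log y)^3$ and
$\log\log H\le\log y$, we have
\begin{equation}\label{eq:sizes}
J\sim(\log y)^3,\qquad H^J=x^{1-o(1)},\qquad Z=x^{o(1)}.
\end{equation}
In particular, $J\ge5(\log\log H)^2$.

Let $\cP$ be the set of primes $\sqrt y<p\le y$ that are regular for
$m$ and satisfy $P^+(p-a)\le y^\theta$. By hypothesis,
$|\cP|=y^{1-o(1)}$. Put
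$$
W=\lcm\{|p-a|~:~p\in\cP\text{ or }p\mid m\}.
$$
Every prime $p$ occurring here is regular for $m$, and $\gcd$
distributes over $\lcm$, so
\begin{equation}\label{eq:gcd}
\gcd(m,W)=\gcd(b,W).
\end{equation}
If $a$ is odd, then $W$ is even. For large $x$, each prime power $q^e$
dividing $W$ has $q\le y^\theta$ and $q^e\le2y$. Consequently no prime
of $\cP$ divides $mW$, and
$$
\log W\le\pi(y^\theta)\log2y\ll y^\theta=o(\log H).
$$

Choose disjoint subsets $\cP_1,\ldots,\cP_J$ of $\cP$, each of size
$N=\lfloor|\cP|/J\rfloor=y^{1-o(1)}$. The products of $t$ distinct
primes from $\cP_j$ are coprime to $W$ and do not exceed~$H$. Their
number is
$$
\binom Nt\ge\Big(\frac Nt\Big)^t=H^{1-\theta-o(1)}.
$$
Let $c_j$ be a positive integer representing a class modulo $W$ that
contains the greatest number of them, and let $\cA_j$ be the set of
those in this class. Since $W=H^{o(1)}$, for large $x$ we have
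\begin{equation}\label{eq:Aj}
|\cA_j|\ge H^{1-\theta-\eps}=H^{1/2+\delta}\qquad(1\le j\le J).
\end{equation}

In view of~\eqref{eq:gcd}, we may let $c$ be the integer given by
Lemma~\ref{lem:class} with $h=c_1\cdots c_J$. Put $V=W^2\le H$. All
the hypotheses of Lemma~\ref{lem:products} are now satisfied. Let
$\ell$ and $k$ be as in that lemma, and write
$$
\ell-a=gk,
$$
so that $\gcd(k,W)=1$ and every prime factor of $g$ divides $W$. If
$q^e\,\|\,W$ with $e\ge1$, then $q^{e+1}\mid V$, and so
$\ell-a\equiv c-a\not\equiv0\pmod{q^{e+1}}$. This shows that
$g\mid W$.

The prime factors of $k$ exceed $H>|abm|$. Hence the congruence
\begin{equation}\label{eq:modk}
a\,m\,h_1\cdots h_J\equiv b\pmod k
\end{equation}
asks that $h_1\cdots h_J$ lie in a certain reduced class modulo $k$.
By Lemma~\ref{lem:products}$\,(ii)$, \eqref{eq:sizes}
and~\eqref{eq:Aj}, and since $k\le2Z$, it holds for at least
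$$
\frac{H^{J(1-\theta-\eps)}}{4Z}=x^{1-\theta-\eps-o(1)}
$$
distinct integers $h_1\cdots h_J$ with $h_j\in\cA_j$. For each of them
put
$$
n=m\,h_1\cdots h_J\,\ell.
$$
Then $n\le mH^JZ\le x$. The sets $\cP_j$ are disjoint, they contain no
prime factor of the squarefree number $m$, and $\ell>H\ge y>m$.
Therefore $n$ is squarefree, and it is plainly composite.

The choice of $c$ gives
$$
n\equiv m\,c_1\cdots c_J\,c\equiv b\pmod W,
$$
so $p-a\mid n-b$ for every prime factor $p\ne\ell$ of $n$, and also
$g\mid n-b$. Since $\ell\equiv a\pmod k$, the
congruence~\eqref{eq:modk} says that $k\mid n-b$. As $g$ and $k$ are
coprime, $\ell-a\mid n-b$ as well. Thus $n\in\cK(a,b)$. Since $\eps$
may be taken arbitrarily small, the proof is complete.

\section{Concluding remarks}\label{sec:remarks}

We end with three questions that the argument leaves open.

\smallskip
\noindent(1)\quad The exponent: One expects that
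$\cK(x;a,b)=x^{1-o(1)}$ for every admissible pair. By
Theorem~\ref{thm:transfer} this would follow from
Lemma~\ref{lem:smooth} for all $\theta>0$, and so from a version
of~\cite[Theorem~1.2]{OA} for the shift $a$ and for primes in a fixed
reduced residue class.

\smallskip
\noindent(2)\quad The case $b=0$: Here every prime factor of $p-a$
must itself divide $n$, so the chain of conditions behind $\cS(a,b)$
is no longer confined to a finite set of primes. The dichotomy of
Theorem~\ref{thm:main} fails, since $\cK(1,0)=\{6,42,1806\}$. We do
not know whether $\cK(a,0)$ is infinite for any $a\ne0$.

\smallskip
\noindent(3)\quad Several shifts: One may ask that $p-a_i\mid n-b_i$
for several pairs $(a_i,b_i)$ at once, as is done in~\cite{Wil} for
$(1,1)$ and $(-1,-1)$. The last prime then introduces the modulus
$\prod_i(\ell-a_i)$. Such moduli are too sparse for
Lemma~\ref{lem:products} in its present form, and one would also need
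many primes $p$ for which none of the numbers $p-a_i$ has a large
prime factor.

\end{document}
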